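\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\gamma}
\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\lambda}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{adef}{Definition}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\title{Hecke groups and the Lindel\"of hypothesis in degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

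\begin{document}
\maketitle

\begin{abstract}\noindent
We prove the Ramanujan bound, with a power saving, for the Poincar\'e series of the
Hecke group $G(\la)$ when $\la$ is large. We deduce that, for every large conductor $q$,
the functional equation of a holomorphic newform has solutions with bounded coefficients
and Lindel\"of exponent $1/2-O(q^{-1/2})$. Thus the Lindel\"of hypothesis without an
Euler product is false in degree two.
\end{abstract}

\section{Introduction}

Let $q>0$ be real and put $\la=\sqrt q$. Fix an even integer $k\ge 2$ and a sign
$\ee=\pm1$. Points of the upper half plane $\HH$ are written $z=x+iy$, and
$e(z):=e^{2\pi i z}$. The Hecke group $G=G(\la)\subset \mathrm{PSL}_2(\R)$ is generated by
$T:z\mapsto z+\la$ and $S:z\mapsto -1/z$. For $\la>2$ it is discrete and has infinite
covolume.

\begin{adef}
The space $\cS=\cS_k(\la,\ee)$ consists of all functions
$$
f(z)=\sum_{n\ge1} a_f(n)\,n^{(k-1)/2}e(nz/\la), \qquad z\in\HH,
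$$
such that $a_f(n)$ has at most polynomial growth and $f(-1/z)=\ee\,(z/i)^k f(z)$.
\end{adef}

For $f\in\cS$ set $L_f(s):=\sum_n a_f(n)n^{-s}$. By Hecke's theory \cite{He,BK}, $L_f$ is
entire of finite order, grows at most polynomially in vertical strips, and satisfies
\begin{equation}\label{fe}
\Lambda_f(s):=\Big(\frac{\sqrt q}{2\pi}\Big)^{s}\,\Gamma\Big(s+\frac{k-1}2\Big)L_f(s)
=\ee\,\Lambda_f(1-s).
\end{equation}
This is a functional equation of degree two and conductor $q$. For integral $q$ it is the
one satisfied by a newform of weight $k$ on $\Gamma_0(q)$ with root number $\ee$. The order
function $\mu_f(\sigma)$ is the infimum of the numbers $A$ with
$L_f(\sigma+it)\ll(1+|t|)^A$. It is convex, and if the series converges absolutely for
$\sigma>1$ then we have the convexity bound $\mu_f(\sigma)\le 1-\sigma$ on $[0,1]$. The
Lindel\"of hypothesis is the statement $\mu_f(1/2)=0$. For newforms the bound
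$\mu_f(1/2)\le1/3$ is due to Good \cite{Go} in level one and to Booker, Milinovich and Ng
\cite{BMN} in general.

\vskip 3mm
Unlike the Riemann hypothesis, the Lindel\"of hypothesis survives taking linear
combinations, and it has been conjectured that it needs no Euler product. The conjecture
asserts that it holds for every Dirichlet series with $a(1)=1$ that has Selberg's other
properties: analytic continuation, a functional equation and the Ramanujan bound
$|a(n)|\le n^{o(1)}$. See \cite[Section 1]{Sm} for a recent statement. Bohr \cite{Bo} gave
series with large order functions but no functional equation. Conrey and Ghosh \cite{CG}
showed that, without an Euler product, the Lindel\"of bound can fail in the conductor
aspect. That leaves open the growth in $t$ of one fixed series. Our main result disproves
the conjecture with the classical equation (\ref{fe}).

\begin{theorem}\label{main}
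There are absolute constants $C>0$ and $q_0>36C^2$ with the following property. For every
real $q\ge q_0$, every even $k\ge2$ and either sign $\ee$, there exists
$f\in\cS_k(\sqrt q,\ee)$ with real coefficients, $a_f(1)=1$ and $a_f(n)\to0$, such that
$$
1-\sigma-\frac{C}{\sqrt q}\le\mu_f(\sigma)\le1-\sigma
\quad\text{for all}\quad 0\le\sigma\le1 .
$$
\end{theorem}

In particular $\mu_f(1/2)>1/3$, and no fixed exponent below $1/2$ follows from (\ref{fe})
and the Ramanujan bound for all conductors. If $g$ is a newform on $\Gamma_0(q)$ with
$q\ge q_0$, for instance one attached to an elliptic curve, then for each $c>0$ one of the
series $L(s,g)\pm cL_f(s)$ has exponent at least $1/2-C/\sqrt q$ on the critical line. So a
uniformly small change of its coefficients preserves the functional equation and destroys
the bound of \cite{BMN}.

Degree two should be the least degree in which the conjecture fails. By the results of
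Kaczorowski and Perelli \cite{KP1,KP7}, a series of smaller degree is a Dirichlet
polynomial, or a combination of shifted Dirichlet $L$-functions with Dirichlet polynomial
coefficients. A counterexample there would contradict the Lindel\"of hypothesis for
Dirichlet $L$-functions.

\vskip 3mm
Hecke knew that his functional equation has infinitely many independent solutions when
$\la>2$. Their place in the extended Selberg class is studied in \cite{KMPSW}, and forms on
these groups are applied to Fourier interpolation in \cite{RS}. The obstacle to using them
here is the Ramanujan bound. There are no Hecke operators, and the usual estimate for the
coefficients of a Poincar\'e series is $n^{\delta-1/2+o(1)}$, where $\delta$ is the
critical exponent of $G$. Because $G$ has a cusp, $\delta>1/2$ for every $\la$
\cite{Be}. Let $P_m\in\cS$ be the $m$th Poincar\'e series, defined in (\ref{pm}), and put
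$p(m,n):=a_{P_m}(n)$.

\begin{theorem}\label{ram}
There are absolute constants $\eta>0$ and $\la_0$ such that, for all real $\la\ge\la_0$,
$$
p(m,n)\ll_{k,\la} n^{-\eta}\quad\text{whenever}\quad 1\le m\le n^{\eta}.
$$
\end{theorem}

Thus each $P_m$ satisfies the Ramanujan bound with a power to spare. No arithmetic
condition is placed on $\la$. We are not aware of an earlier proof of the Ramanujan bound
for any non-zero element of $\cS$ with $q$ irrational.

If the Ramanujan bound is only required in mean square, then the convexity bound is
attained exactly, and for every group $G(\la)$ of infinite covolume.

\begin{theorem}\label{mean}
For every real $q>4$, every even $k\ge2$ and either sign $\ee$, there exists
$f\in\cS_k(\sqrt q,\ee)$ with $\sum_{n\le X}|a_f(n)|^2\ll X$ and $\mu_f(\sigma)=1-\sigma$
for all $0\le\sigma\le1$.
\end{theorem}

Section \ref{groups} expresses $p(m,n)$ as a sum over continued fractions. In section
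\ref{sums} we find cancellation in such sums with an exponent that does not depend on
$\la$. For this we combine van der Corput's method with an argument of Bourgain and Dyatlov
\cite{BD} and a sum-product estimate of Orponen, de Saxc\'e and Shmerkin \cite{OSS}. Since
$\delta\to1/2$ as $\la\to\infty$, this gives Theorem \ref{ram} in section \ref{ramsec}. In
section \ref{large} we construct Poincar\'e series whose coefficients imitate $n^{it}$ on a
range of length comparable to $t$, and section \ref{order} completes the proofs of Theorems
\ref{main} and \ref{mean}.

\section{Hecke groups}\label{groups}

\subsection{}
From now on $\la>2$, so that $G$ is the free product of $\langle S\rangle$ and
$G_\infty:=\langle T\rangle$. A {\it word} of length $r=r(w)\ge0$ is a string
$w=j_1\cdots j_r$ of non-zero integers, called its digits. Put
$$
g_j:=ST^j=\begin{pmatrix}0&-1\\1&\la j\end{pmatrix},\qquad
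g_w:=g_{j_1}\cdots g_{j_r},\qquad \g_w:=g_wS .
$$
Each element of $G$ outside $G_\infty$ equals $T^i\g_wT^j$ for exactly one word $w$ and one
pair $i,j\in\Z$. Every $g_j$ maps the closed unit disc into the disc $|z|\le1/(\la-1)$. In
particular $g_w(0)$ is finite, and we may define
$$
x_w:=B/D,\qquad y_w:=-C/D,\qquad c_w:=|D|\qquad\text{for}\quad
g_w=\begin{pmatrix}A&B\\C&D\end{pmatrix}.
$$
If $\g_w=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ then $x_w=a/c$,
$y_w=d/c$ and $c_w=|c|$. The empty word has $x_w=y_w=0$ and $c_w=1$. The anti-automorphism
$\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\mapsto
\left(\begin{smallmatrix}A&-C\\-B&D\end{smallmatrix}\right)$ fixes every $g_j$. Hence
reversing a word preserves $c_w$ and exchanges $x_w$ with $y_w$.

Direct calculation gives
\begin{equation}\label{mob}
g_u(x)=x_u+\frac{x}{c_u^2(1-y_ux)},\qquad
g_u(x)-g_u(x')=\frac{x-x'}{c_u^2(1-y_ux)(1-y_ux')},
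\end{equation}
and, for the concatenation of two words,
\begin{equation}\label{concat}
x_{uv}=g_u(x_v),\qquad c_{uv}=c_uc_v(1-y_ux_v).
\end{equation}
To isolate one digit, write $w=ujv$ and $\ell:=\la j+y_u+x_v$. Then (\ref{mob}),
(\ref{concat}) and reversal show that
\begin{equation}\label{digit}
x_w=x_u-\frac1{c_u^2\ell},\qquad y_w=y_v-\frac1{c_v^2\ell},\qquad c_w=c_uc_v|\ell| .
\end{equation}

\begin{lemma}\label{basic}
Let $\la>2$.
\begin{enumerate}
\item For every word, $|x_w|,|y_w|\le1/(\la-1)$ and $|y_w|+1/c_w\le1$.
\item If $w=j_1\cdots j_r$ then
$(\la-1)^r\prod_i|j_i|\le c_w\le(\la+1)^r\prod_i|j_i|$.
\item We have $\sum_w c_w^{-2}<\infty$.
\item If $\la\ge100$ and $1\le\beta\le\sqrt\la$ then
$\sum_w\beta^{r(w)}c_w^{-1-10\beta/\la}\le2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first bounds in (i) follow from $x_w=g_w(0)$ and reversal. Next,
$|x_w|+1/c_w\le1$ holds for the empty word. If it holds for $v$, then (\ref{digit}) with
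$u$ empty gives
$$
|x_{jv}|+\frac1{c_{jv}}=\frac{1+1/c_v}{|\la j+x_v|}\le\frac{2-|x_v|}{\la-|x_v|}\le1 .
$$
Reversal completes (i). Part (ii) follows by induction from $c_{jv}=c_v|\la j+x_v|$.

For (iii) let $I=(1/(\la-1),1)$. The sets $g_j([-1,1])$ are disjoint from each other and
from $I$. Therefore the intervals $g_w(I)\subset[-1,1]$ are pairwise disjoint, and by
(\ref{mob}) they have length at least $|I|c_w^{-2}/4$.

By (ii), the sum in (iv) is at most the geometric series with ratio
$$
\frac{2\beta\,\zeta(1+10\beta/\la)}{\la-1}\le\frac{2\beta+\la/5}{\la-1}<\frac12 .\qedhere
$$
\end{proof}

\subsection{}
Let $\chi$ be the character of $G$ with $\chi(T)=1$ and $\chi(S)=i^k\ee$, and write
$(\phi|_k\g)(z)=(cz+d)^{-k}\phi(\g z)$. For a finite sum
$\phi(z)=\sum_{m\ge1}b_mm^{(k-1)/2}e(mz/\la)$ define
\begin{equation}\label{pm}
P[\phi]:=\sum_{\g\in G_\infty\backslash G}\chi(\g)\,\phi|_k\g,\qquad
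P_m:=P\big[m^{(k-1)/2}e(m\,\cdot/\la)\big].
\end{equation}
The cosets are represented by the identity and the elements $\g_wT^j$. The term belonging
to $\g_wT^j$ is $O_\phi(c_w^{-k}|z+\la j+y_w|^{-k})$, so by Lemma \ref{basic}(iii) the
series converges absolutely and locally uniformly. It satisfies
$P[\phi]|_k\g=\chi(\g)P[\phi]$.

The classical evaluation of the sum over $j$ by Poisson summation
\cite[Section 3.2]{Iw} treats one double coset at a time and makes no use of the covolume.
After reversing the words it gives
\begin{equation}\label{pmn}
p(m,n)=\delta_{mn}+\frac{2\pi}{\la}\sum_w\frac{\ee_w}{c_w}\,
e\Big(\frac{nx_w+my_w}{\la}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{\la c_w}\Big)
\end{equation}
for $n\ge1$, and there are no terms with $n\le0$. Here the sign
$\ee_w:=i^k\chi(S)^{r(w)+1}$ depends only on the length of $w$.

We use two standard formulas for the Bessel function \cite[Chapters II, VII]{Wa}:
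\begin{align}
J_{k-1}(x)&=\frac1{2\pi}\int_0^{2\pi}e^{ix\sin u-i(k-1)u}\,du,\label{bes1}\\
J_{k-1}(x)&=x^{-1/2}\big(e^{ix}\Omega(x)+e^{-ix}\overline{\Omega(x)}\big),\qquad
x^h\Omega^{(h)}(x)\ll_{k,h}1\quad(x\ge1,\ h\ge0).\label{bes2}
\end{align}
By (\ref{bes1}), $J_{k-1}$ and all its derivatives are bounded by $1$, and
$|J_{k-1}(x)|\le|x|$. Hence $p(m,n)\ll\sqrt{mn}$ and $P_m\in\cS$. Changing the sign of all
digits changes the signs of $x_w$ and $y_w$, so $p(m,n)$ is real. For $\la\ge100$, Lemma
\ref{basic}(iv) also gives
\begin{equation}\label{p11}
|p(1,1)-1|\le16\pi^2/\la^2<1 .
\end{equation}

\section{Exponential sums over words}\label{sums}

\subsection{}
In this section $\la\ge100$ and no implied constant depends on $\la$.

\begin{adef}
A box of length $r$ is a set of words $B=D_1\times\cdots\times D_r$, where each $D_i$ is
one of the two sets $\pm\{M_i,M_i+1,\dots,2M_i-1\}$ with $M_i\in\{1,2,4,8,\dots\}$. The
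numbers $M_i$ are its sides.
\end{adef}

The boxes partition the set of words. We have $|B|=M_1\cdots M_r$ and, by Lemma
\ref{basic}(ii),
\begin{equation}\label{cbox}
|B|\le c_w\le\la^{2r}|B|\quad\text{for all}\quad w\in B.
\end{equation}
The symbols $\E$ and $\PP$ refer to the uniform distribution on a box, under which the
digits are independent. Our goal is the following estimate.

\begin{prop}\label{box}
There is an absolute constant $\theta\in(0,1/200)$ with the following property. Let
$\xi\ge1$, let $\alpha,\tau\in[-\xi^\theta,\xi^\theta]$, and let $B$ be a box of length $r$
with
$$
\la^{2r}\le\xi^\theta,\qquad \xi^{1/2-\theta}\le|B|\le\xi^{1/2+\theta}.
$$
Then
$$
\E_{w\in B}\;e(\xi x_w+\alpha y_w)\,c_w^{i\tau}\ll\xi^{-\theta}.
$$
\end{prop}

We quote two results. The first is van der Corput's estimate
\cite[Theorems 5.9, 5.11, 5.13]{Ti}. Let $h\ge2$ and $M\ge1$, and let $\varphi$ be a smooth
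real function with $|\varphi^{(h)}|\asymp\Delta$ on an interval $I$ of length at most $M$.
Then
\begin{equation}\label{vdc}
\sum_{j\in I}e(\varphi(j))\ll M\Delta^{1/(2^h-2)}+M^{1-2^{2-h}}\Delta^{-1/(2^h-2)},
\end{equation}
with a constant depending only on $h$ and the constants in $\asymp$.

The second is a sum-product estimate of Orponen, de Saxc\'e and Shmerkin, which sharpens a
theorem of Bourgain \cite{Bou}.

\begin{theorem}[{\cite[Theorem 1.5]{OSS}}]\label{sp}
There is an absolute constant $\rho\in(0,1/2]$ with the following property. Let $H$ be real
with $|H|\ge1$, and let $\nu_1,\nu_2,\nu_3$ be probability measures on $[-1,1]$ with
\begin{equation}\label{energy}
\iint\big(|\zeta-\zeta'|+|H|^{-1}\big)^{-2/5}\,d\nu_i(\zeta)\,d\nu_i(\zeta')\le|H|^\rho
\qquad(i=1,2,3).
\end{equation}
Then
$\iiint e(H\zeta_1\zeta_2\zeta_3)\,d\nu_1(\zeta_1)\,d\nu_2(\zeta_2)\,d\nu_3(\zeta_3)
\ll|H|^{-\rho}$.
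\end{theorem}

This is their theorem for three measures and the exponents $s_1=s_2=s_3=2/5$, whose sum
exceeds $1$. Their hypothesis is on the $2/5$-energy of $\nu_i$ smoothed at scale
$|H|^{-1}$, which is at most a constant times the left side of (\ref{energy}).

\subsection{}
When no side of a box is large, the points $x_w$ are spread out like a set of dimension
$1/2$.

\begin{lemma}\label{spread}
Let $Z\ge1$ and let $B$ be a box of length $r$, with $\la^{2r}\le Z$ and all sides at most
$Z$.
\begin{enumerate}
\item For every interval $I$ we have $\PP(x_w\in I)\le Z^2|I|^{1/2}+|B|^{-1}$.
\item Let $0\le\beta\le1$ and $\Delta\ge|B|^{-2}$. If $\varphi$ is a real $C^1$ function on
$[-1/2,1/2]$ with $|\varphi'|\ge\beta$, then
$$
\E\,\big(|\varphi(x_w)|+\Delta\big)^{-2/5}\ll Z^2(\beta+\Delta)^{-2/5}.
$$
\end{enumerate}
Both statements also hold with $y_w$ in place of $x_w$.
\end{lemma}
\begin{proof}
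Put $Q_i:=M_1\cdots M_i$ and $Q_0:=1$. Suppose that $w=ujv$ and $w'=uj'v'$ in $B$ first
differ in position $i$, and let $\ell,\ell'$ be as in (\ref{digit}). Then
$|\ell-\ell'|\ge\la-2\ge1$ and $|\ell|,|\ell'|\le\la^2M_i$. Applying (\ref{cbox}) to $u$ we
get
$$
|x_w-x_{w'}|=\frac{|\ell-\ell'|}{c_u^2|\ell\ell'|}\ge(ZQ_i)^{-2}.
$$
Now take the largest $i\in\{1,\dots,r\}$ with $(ZQ_i)^{-2}>|I|$, or $i=0$ if there is none.
All words with $x_w\in I$ have the same first $i$ digits, so $\PP(x_w\in I)\le1/Q_i$. If
$i=r$ this is $|B|^{-1}$. Otherwise $1/Q_i\le Z/Q_{i+1}\le Z^2|I|^{1/2}$. This proves (i).

Part (ii) is trivial if $\beta\le\Delta$, so let $\beta>\Delta$. For $t\ge\Delta$ the set
where $|\varphi|\le t$ is an interval of length at most $2t/\beta$. Since
$|B|^{-1}\le(t/\beta)^{1/2}$, part (i) gives
$\PP(|\varphi(x_w)|\le t)\ll Z^2(t/\beta)^{1/2}$. Summing over $t=2^i\Delta\le\beta$, $i\ge0$,
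we find that the expectation is
$$
\ll\beta^{-2/5}+Z^2\sum_t t^{-2/5}(t/\beta)^{1/2}\ll Z^2\beta^{-2/5}.
$$
The last assertion follows by reversing the box.
\end{proof}

\subsection{}
\begin{proof}[Proof of Proposition \ref{box}]
Let $E$ denote the average to be estimated, and put
$\psi(w):=e(\alpha y_w)c_w^{i\tau}$. We may assume that $\xi$ is large. Set
$Z:=\xi^\vartheta$. The absolute constant $\vartheta\in(0,1/200)$ will be fixed in the
first case below, and $\theta\le\vartheta/8$ will be chosen after it. Thus $\la^{2r}$,
$|\alpha|$ and $|\tau|$ are all at most $Z$.

\vskip 3mm
{\bf All sides are at most $Z$.} In this case $X\lessapprox Y$ means $X\ll Z^{O(1)}Y$, with
constants independent of $\vartheta$ and $\theta$. Put $V:=\xi^{1/26}$ and $U:=V^2$. Read
the sides from the left, and make a cut as soon as the product of the sides since the
previous cut reaches $U$. Stop after six cuts. This writes each $w\in B$ as
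$$
w=ud,\qquad u=b_1a_1b_2a_2b_3a_3,
$$
where the seven words range independently over boxes. The first six boxes have between $U$
and $ZU$ elements, and the last has at least $VZ^{-7}>1$. Lemma \ref{spread} applies to all
of them, and (\ref{cbox}) gives
$$
U\le c_{a_i},c_{b_i}\le Z^2U,\qquad c_d\ge VZ^{-7}.
$$
By (\ref{mob}), (\ref{concat}) and reversal, any two words $v,v'$ satisfy
\begin{equation}\label{near}
x_{vv'}=x_v+O(c_v^{-2}),\qquad y_{vv'}=y_{v'}+O(c_{v'}^{-2}).
\end{equation}
Hence $y_w=y_d+O(c_d^{-2})$ and $y_u=y_{a_3}+O(U^{-2})$. With (\ref{concat}) it follows that
$$
\big|\psi(w)-c_u^{i\tau}\psi_0(a_3,d)\big|\lessapprox V^{-2},\qquad
\psi_0(a_3,d):=e(\alpha y_d)\,c_d^{i\tau}(1-y_{a_3}x_d)^{i\tau}.
$$
Write $a=(a_1,a_2,a_3)$ and $b=(b_1,b_2,b_3)$, and let $d'$ be an independent copy of $d$.
We apply the Cauchy--Schwarz inequality in $u$ and expand the square. As $\psi_0$ has
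modulus one and does not involve $b$, the result is
\begin{equation}\label{cs}
|E|^2\lessapprox V^{-4}+
\E_{a,d,d'}\Big|\E_b\;e\big(\xi\,(g_u(x_d)-g_u(x_{d'}))\big)\Big| .
\end{equation}

Next we factor the phase. Let $a_0$ be the empty word and set
$$
\beta_i(b_i):=(1-y_{a_{i-1}}x_{b_i})\,c_{b_i}\,(1-y_{b_i}x_{a_i}),\qquad
\zeta_i(b_i):=\frac{U^2}{4\beta_i(b_i)^2}.
$$
Then $Z^{-4}\ll\zeta_i\le1$. Repeated use of (\ref{concat}) and (\ref{near}) gives
$c_u=c_{a_1}c_{a_2}c_{a_3}\beta_1\beta_2\beta_3(1+O(U^{-2}))$. So by (\ref{mob})
$$
\xi\big(g_u(x_d)-g_u(x_{d'})\big)=H\zeta_1\zeta_2\zeta_3\big(1+O(U^{-2})\big),
$$
where
$$
H:=\frac{64\,\xi\,(x_d-x_{d'})}
{U^6(c_{a_1}c_{a_2}c_{a_3})^2(1-y_{a_3}x_d)(1-y_{a_3}x_{d'})}
$$
is independent of $b$. Since $\xi U^{-12}=V^2$, we have
\begin{equation}\label{hsize}
Z^{-12}V^2|x_d-x_{d'}|\ll|H|\ll V^2 .
\end{equation}
Replacing the phase in (\ref{cs}) by $H\zeta_1\zeta_2\zeta_3$ therefore costs $O(V^{-2})$.
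Also $|H|\le U^2$, and by (\ref{hsize}) and Lemma \ref{spread}(i),
\begin{equation}\label{hsmall}
\PP(|H|<V)\lessapprox V^{-1/2}.
\end{equation}

For fixed $a$ the variables $\zeta_1,\zeta_2,\zeta_3$ are independent. We check that their
distributions usually satisfy (\ref{energy}). With $b_i'$ an independent copy of $b_i$, put
$$
\mathcal E_i(a):=\E_{b_i,b_i'}\big(|\zeta_i(b_i)-\zeta_i(b_i')|+U^{-2}\big)^{-2/5}.
$$
Fix $a_{i-1}$, $b_i$ and $b_i'$. Then
$\log\beta_i(b_i)-\log\beta_i(b_i')=\varphi(x_{a_i})$, where
$$
\varphi(x)=\text{const}+\log\frac{1-y_{b_i}x}{1-y_{b_i'}x},\qquad
|\varphi'(x)|=\frac{|y_{b_i}-y_{b_i'}|}{(1-y_{b_i}x)(1-y_{b_i'}x)}
\ge\frac{|y_{b_i}-y_{b_i'}|}2 .
$$
Moreover $|\zeta_i(b_i)-\zeta_i(b_i')|\gg Z^{-4}|\varphi(x_{a_i})|$. Apply Lemma
\ref{spread}(ii) with $\Delta=U^{-2}$, first to $x_{a_i}$ and then to $y_{b_i}$:
$$
\E_a\,\mathcal E_i(a)\lessapprox
\E_{b_i,b_i'}\big(|y_{b_i}-y_{b_i'}|+U^{-2}\big)^{-2/5}\lessapprox1 .
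$$
By Markov's inequality and (\ref{hsmall}), outside a set of $(a,d,d')$ of probability
$\lessapprox V^{-\rho}$ we have $V\le|H|\le U^2$ and $\mathcal E_i(a)\le V^\rho$ for
$i=1,2,3$. These inequalities imply (\ref{energy}), and Theorem \ref{sp} then gives
$\E_b\,e(H\zeta_1\zeta_2\zeta_3)\ll V^{-\rho}$. Altogether
$|E|^2\lessapprox V^{-\rho}$. We now fix $\vartheta$ so small that the power of $Z$ in this
estimate is at most $V^{\rho/2}$. Then $E\ll\xi^{-\rho/104}$, which suffices if
$\theta\le\rho/104$.

\vskip 3mm
{\bf Some side $M$ exceeds $Z$.} Write $w=ujv$, where $j$ is the digit belonging to this
side, and fix $u$ and $v$. By (\ref{digit}), the total variation of $\psi(w)$ as a function
of $j$ is $O(|\alpha|+|\tau|)=O(\xi^\theta)$, and
$$
\xi x_w=\xi x_u\pm\frac{Y}{|j|+\beta},\qquad Y:=\frac{\xi}{\la c_u^2},
$$
with a fixed sign and a fixed $\beta\in[-1/2,1/2]$. From (\ref{cbox}) we get
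$\la c_u^2\le\la^{4r}|B|^2M^{-2}\le\xi^{1+4\theta}M^{-2}$. Since
$M>\xi^\vartheta\ge\xi^{8\theta}$, it follows that
$$
M^{3/2}\le Y\le M^{1/\vartheta}.
$$
Thus there is an integer $h$ with $2\le h\le1/\vartheta+1$ for which $\Delta:=YM^{-h-1}$
lies in $[M^{-3/2},M^{-1/2}]$. The $h$th derivative of the phase has size $\Delta$. Using
$2^{h-1}\le2^h-2\le2^h$ in (\ref{vdc}), we see that the sum of $e(\xi x_w)$ over any
subinterval of the range of $j$ is $O(M^{1-2^{-h-1}})$. Partial summation, followed by
averaging over $u$ and $v$, gives
$$
E\ll\xi^{\theta-\vartheta'},\qquad\vartheta':=\vartheta\,2^{-1/\vartheta-2}.
$$
Both cases are therefore covered by
$\theta:=\min(\vartheta/8,\ \rho/104,\ \vartheta'/2)$.
\end{proof}

\subsection{}
Proposition \ref{box} is related to the Fourier decay of Patterson--Sullivan measures. In
its first case, the alternating blocks, the use of Cauchy--Schwarz, and the use of the
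distortion of M\"obius maps to verify non-concentration all come from Bourgain and Dyatlov
\cite{BD}. Their exponent depends only on $\delta$, but their groups have no cusps. Power
decay in the presence of cusps is proved by Leclerc, Paukkonen and Sahlsten \cite{LPS},
with an exponent that depends on the distortion and on the tail of a coding of the limit
set. See also \cite{LS} for quantitative decay when $\delta>1/2$. For $G(\la)$ the tail
exponent tends to zero as $\la\to\infty$, while we need a saving that exceeds
$\delta-1/2$. This is why words with a large digit are not discarded, and are instead
summed with cancellation in the second case.

\section{The Ramanujan bound}\label{ramsec}

With $\theta$ as in Proposition \ref{box}, put
\begin{equation}\label{consts}
\eta:=\theta/160,\qquad \la_0:=(10/\eta)^2 .
\end{equation}

\begin{thmtwo}
For all real $\la\ge\la_0$ we have $p(m,n)\ll_{k,\la}n^{-\eta}$ whenever $1\le m\le n^\eta$.
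\end{thmtwo}
\begin{proof}
We may assume that $n$ is large in terms of $k$ and $\la$, so that $m\neq n$. Set
$$
\xi:=\frac n\la,\qquad\alpha:=\frac m\la,\qquad X:=\frac{4\pi\sqrt{mn}}\la,\qquad
R:=n^{\theta/20},\qquad\omega:=\frac{10}{\sqrt\la}\le\eta .
$$
Then $n^{1/2}\ll X\ll n^{(1+\eta)/2}$ and $XR^4\le n$. By Lemma \ref{basic}(iv),
\begin{equation}\label{count}
\sum_w\la^{r(w)/2}c_w^{-1-\omega}\le2 .
\end{equation}
By (\ref{pmn}) we must bound
$\Sigma:=\sum_w\ee_wc_w^{-1}e(\xi x_w+\alpha y_w)J_{k-1}(X/c_w)$.

Fix a smooth function $W_0:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside
$[-2,2]$. Insert the factor $W_0(\log(X/c_w)/\log R)$ in $\Sigma$. For positive
$x\notin[R^{-1},R]$ we have $J_{k-1}(x)\ll\min(x,x^{-1/2})\le R^{-1/4}x^\omega$. So by
(\ref{count}) this changes $\Sigma$ by $O(R^{-1/4}n^\omega)$. The remaining words have
$c_w\le n$, and by (\ref{count}) again those with $\la^{r(w)}>R$ contribute
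$O(R^{-1/2}n^\omega)$. Thus
\begin{equation}\label{trunc}
\Sigma=\frac1X\sum_{\la^{r(w)}\le R}\ee_w\,e(\xi x_w+\alpha y_w)\,
\Phi\Big(\log\frac X{c_w}\Big)+O(R^{-1/4}n^\omega)
\end{equation}
with $\Phi(v):=e^vJ_{k-1}(e^v)W_0(v/\log R)$. Both $\Phi$ and $\Phi''$ are $O(R^6)$ and
vanish for $|v|\ge2\log R$. By Fourier inversion,
$$
\Phi\Big(\log\frac X{c_w}\Big)=\int_\R\widehat\Phi(\tau)X^{-i\tau}c_w^{i\tau}\,d\tau
\qquad\text{with}\qquad\widehat\Phi(\tau)\ll\frac{R^7}{1+\tau^2}.
$$

The range of summation in (\ref{trunc}) is a union of boxes, and $\ee_w$ is constant on
each. If a box $B$ contains a non-zero term then (\ref{cbox}) gives
$XR^{-4}\le|B|\le XR^2$. Hence $B$ and $\alpha$ satisfy the hypotheses of Proposition
\ref{box}. Use the proposition for $|\tau|\le\xi^\theta$ and the trivial bound for
$|\tau|>\xi^\theta$. The contribution of $B$ to (\ref{trunc}) is then
$O(X^{-1}|B|R^7n^{-\theta})$.

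Every word in such a box has $c_w\le XR^4$, so by (\ref{count}) these boxes contain at most
$2XR^4n^\omega$ words in all. As $n^\theta=R^{20}$, we conclude that
$$
\Sigma\ll(R^{-9}+R^{-1/4})\,n^\omega\ll n^{\eta-\theta/80}=n^{-\eta}.\qedhere
$$
\end{proof}

\section{Constructing resonant forms}\label{large}

\subsection{}
We return to an arbitrary $\la>2$, and let implied constants depend on $k$ and $\la$. Fix
$\kappa\in(0,1/10]$ with $2(1+\kappa)^3\le\la$ and put $\alpha_0:=\frac12(1+\kappa)^{-2}$,
so that
\begin{equation}\label{a0}
\frac{1+\kappa}\la\le\alpha_0<\frac1{2(1+\kappa)} .
\end{equation}
Fix also a non-zero smooth function $W\ge0$ supported in $[1,1+\kappa]$. For a large
integer $N$ define
$$
b_m:=W(m/N)\,m^{\pi iN},\qquad\phi_N(z):=\sum_mb_mm^{(k-1)/2}e(mz/\la),\qquad
F_N:=P[\phi_N]=\sum_mb_mP_m .
$$
Choosing coefficients that resonate with $m^{it}$ is the usual way to make a Dirichlet
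series large. The form $F_N\in\cS$ is a smooth truncation of the analog for $G$ of Cohen's
kernel for $L$-values, see \cite{Ko}. The range of $m$ is chosen so that $\phi_N$ is
concentrated near $\Re z\equiv\la/2$ modulo $\la$, above a gap in the limit set of $G$. The
next lemma expresses this.

\begin{lemma}\label{theta}
Let $W_1$ be smooth and supported in $[1,1+\kappa]$. For real $\alpha,v$ put
$$
\Theta(\alpha,v):=\sum_mW_1(m/N)\,m^{\pi iN}e\big(\alpha m+2v\sqrt{mN}\big).
$$
\begin{enumerate}
\item If $|\alpha|+|v|\le\alpha_0$ then $\Theta(\alpha,v)\ll_AN^{-A}$ for every $A>0$.
\item If $|\alpha|\le\alpha_0$, or if $v=0$, then $\Theta(\alpha,v)\ll\sqrt{N(1+|v|)}$.
\end{enumerate}
The constants depend on $W_1$ only through bounds for $W_1$ and its derivatives.
\end{lemma}
\begin{proof}
Poisson summation gives
\begin{equation}\label{poi}
\Theta(\alpha,v)=N^{1+\pi iN}\sum_{l\in\Z}\int W_1(x)\,e(N\varphi_l(x))\,dx,\qquad
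\varphi_l(x):=\tfrac12\log x+(\alpha-l)x+2v\sqrt x ,
\end{equation}
and we have
$$
\varphi_l'(x)=\frac1{2x}+\alpha+\frac v{\sqrt x}-l,\qquad
\varphi_l''(x)=-\frac1{2x^2}-\frac v{2x^{3/2}} .
$$
By (\ref{a0}), the numbers $1/(2x)+\beta$ with $1\le x\le1+\kappa$ and $|\beta|\le\alpha_0$
lie in a compact subset of $(0,1)$. In case (i) this shows that
$|\varphi_l'|\gg1+|l|$. The higher derivatives are bounded, and repeated integration by
parts proves (i).

Turning to (ii), if $v=0$ or $|v|\ge2$ then $|\varphi_0''|\asymp1+|v|$. The bound follows
from partial summation and (\ref{vdc}) with $h=2$ and $\Delta=(1+|v|)/N$. Suppose finally
that $|v|\le2$ and $|\alpha|\le\alpha_0$. The terms of (\ref{poi}) with $|l|\ge4$ are
negligible, as in (i). For the others, note that
$$
\varphi_l'(x)+2x\varphi_l''(x)=\alpha-\frac1{2x}-l
$$
is bounded away from zero. So $|\varphi_l'|+|\varphi_l''|\gg1$, and all derivatives of
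$\varphi_l$ are bounded. We may therefore split $[1,1+\kappa]$ into $O(1)$ intervals, on
each of which $|\varphi_l'|\gg1$ or $|\varphi_l''|\gg1$. Integration by parts in the first
situation, and the second derivative test \cite[Lemma 4.4]{Ti} in the second, bound each
integral by $O(N^{-1/2})$.
\end{proof}

\begin{lemma}\label{kbound}
For $|\alpha|\le1/\la$ and $\beta>0$ put
$K(\alpha,\beta):=\sum_mb_m\,e(\alpha m)J_{k-1}(4\pi\beta\sqrt{mN})$. Then
$K(\alpha,\beta)\ll\min(1,\beta)$. If $|\alpha|+\beta\le\alpha_0$ then
$K(\alpha,\beta)\ll\beta N^{-1}$.
\end{lemma}
\begin{proof}
Suppose first that $|\alpha|+\beta\le\alpha_0$, and take $W_1=W$. By (\ref{bes1}), and
since $k-1\neq0$,
$$
K(\alpha,\beta)=\frac1{2\pi}\int_0^{2\pi}
\big(\Theta(\alpha,\beta\sin u)-\Theta(\alpha,0)\big)e^{-i(k-1)u}\,du
\ll\beta\max_{|v|\le\beta}|\partial_v\Theta(\alpha,v)| .
$$
Now $\partial_v\Theta$ is $4\pi iN$ times the sum $\Theta$ formed with the weight
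$\sqrt x\,W(x)$. Lemma \ref{theta}(i) gives $K\ll\beta N^{-1}$.

Otherwise $\beta>\alpha_0-1/\la\gg1$. By (\ref{bes2}), $K$ is $(\beta N)^{-1/2}$ times a sum
of two expressions $\Theta(\alpha,\pm\beta)$, whose weights have derivatives bounded
independently of $\beta$ and $N$. Lemma \ref{theta}(ii) gives $K\ll1$.
\end{proof}

\subsection{}
Define a linear functional on $\cS$ by
$$
\mathcal L_N(f):=\sum_na_f(n)\overline{b_n}=\sum_na_f(n)\,n^{-\pi iN}W(n/N).
$$
We show that it is large on $F_N$, although $F_N$ is small in two senses.

\begin{prop}\label{fn}
Let $\la>2$ and let $N$ be large.
\begin{enumerate}
\item We have $|\mathcal L_N(F_N)|\gg N$.
\item We have $y^{k/2}|F_N(z)|\ll1$ on $\HH$, uniformly in $N$.
\item If $\la\ge\la_0$ then $a_{F_N}(n)\to0$ as $n\to\infty$, and
$\sup_n|a_{F_N}(n)|\ll N^{5/(\eta\la)}$.
\end{enumerate}
\end{prop}
\begin{proof}
By (\ref{pmn}),
\begin{equation}\label{afn}
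a_{F_N}(n)=b_n+\frac{2\pi}\la\sum_w\frac{\ee_w}{c_w}\,e\Big(\frac{nx_w}\la\Big)
K\Big(\frac{y_w}\la,\frac{\sqrt{n/N}}{\la c_w}\Big).
\end{equation}
If $n\le(1+\kappa)N$, then Lemma \ref{basic}(i) and (\ref{a0}) show that the arguments of
$K$ satisfy $|\alpha|+\beta\le(1+\kappa)/\la\le\alpha_0$ for every $w$. Lemmas
\ref{kbound} and \ref{basic}(iii) now give $a_{F_N}(n)=b_n+O(N^{-1})$. Therefore
$\mathcal L_N(F_N)=\sum_nW(n/N)^2+O(1)$, which proves (i).

For (ii), observe that
$$
\phi_N(z)=N^{(k-1)/2}e^{-\pi Ny/\la}\,\Theta(x/\la,0)\quad\text{with}\quad
W_1(u)=W(u)\,u^{(k-1)/2}e^{-\pi Ny(2u-1)/\la}.
$$
The derivatives of this weight are bounded independently of $N$ and $y$. So Lemma
\ref{theta} gives
\begin{equation}\label{phib}
y^{k/2}|\phi_N(z)|\ll1\quad\text{on }\HH,\qquad\qquad
\phi_N(z)\ll1\quad\text{for }|x|\le1 .
\end{equation}
The function $y^{k/2}|F_N(z)|$ is $G$-invariant. We may therefore take $z$ in the standard
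fundamental domain, where $|z+\la j|\ge1$ for all $j\in\Z$. Every point
$\g_wT^jz=g_w(-1/(z+\la j))$ then lies in the closed unit disc, and
$|z+\la j+y_w|\gg|z+\la j|$ by Lemma \ref{basic}(i). With (\ref{phib}) and $k\ge2$ we obtain
$$
y^{k/2}|F_N(z)|\ll1+\sum_{w,j}\Im(\g_wT^jz)^{k/2}
\ll1+\sum_w\frac1{c_w^2}\sum_j\frac y{|z+\la j|^2}\ll1 .
$$

For (iii), use $\min(1,\beta)\le\beta^{10/\la}$ in (\ref{afn}). Then Lemma \ref{basic}(iv)
gives $a_{F_N}(n)\ll n^{5/\la}$ for all $n$. This is $O(N^{5/(\eta\la)})$ when
$n\le(2N)^{1/\eta}$. For larger $n$, Theorem \ref{ram} applies to every $m$ with
$b_m\neq0$, and so $a_{F_N}(n)\ll Nn^{-\eta}\le1$.
\end{proof}

\section{The order function}\label{order}

\subsection{}
Large values of $\mathcal L_N(f)$ force $L_f$ to be large throughout the critical strip.

\begin{lemma}\label{mu}
Let $f\in\cS$ and $0\le\Delta<1/2$. If the sequence $N^{\Delta-1}\mathcal L_N(f)$ is
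unbounded, then $\mu_f(\sigma)\ge1-\sigma-\Delta$ for all $0\le\sigma\le1$.
\end{lemma}
\begin{proof}
The Mellin transform $\widetilde W$ of $W$ is entire and decays rapidly in vertical strips.
By Mellin inversion and a shift of contour,
$$
\mathcal L_N(f)=\frac1{2\pi i}\int_{\Re s=1/2}L_f(s+\pi iN)\,\widetilde W(s)N^s\,ds .
$$
If $\mu_f(1/2)<1/2-\Delta$ this is $O(N^{1-\Delta})$, contrary to our assumption. So
$\mu_f(1/2)\ge1/2-\Delta$. Equation (\ref{fe}) and Stirling's formula give
$\mu_f(1-\sigma)=\mu_f(\sigma)+2\sigma-1$. By convexity,
$$
1-2\Delta\le2\mu_f(1/2)\le\mu_f(\sigma)+\mu_f(1-\sigma)=2\mu_f(\sigma)+2\sigma-1 .\qedhere
$$
\end{proof}

\subsection{}
We pass from the sequence $F_N$ to a single form by the uniform boundedness principle.
Category arguments were applied to order functions by Kahane and Queff\'elec \cite{KQ}.
With $\eta$ as in (\ref{consts}), put $C:=10/\eta$ and $q_0:=\la_0^2=C^4$. Clearly
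$q_0>36C^2$.

\begin{thmone}
For every real $q\ge q_0$, every even $k\ge2$ and either sign $\ee$, there exists
$f\in\cS_k(\sqrt q,\ee)$ with real coefficients, $a_f(1)=1$ and $a_f(n)\to0$, such that
$$
1-\sigma-\frac{C}{\sqrt q}\le\mu_f(\sigma)\le1-\sigma
\quad\text{for all}\quad0\le\sigma\le1 .
$$
\end{thmone}
\begin{proof}
Let $\mathcal R$ be the real vector space of all $f\in\cS$ whose coefficients are real and
tend to zero, with norm $\sup_n|a_f(n)|$. Convergence in this norm implies locally uniform
convergence on $\HH$, which preserves the transformation law. Hence $\mathcal R$ is a
Banach space.

The map $f(z)\mapsto\overline{f(-\bar z)}$ preserves $\cS$ and conjugates the coefficients.
By Proposition \ref{fn}(iii) we can therefore write $F_N=F_N'+iF_N''$, where $F_N'$ and
$F_N''$ are elements of $\mathcal R$ with norm $O(N^{C/(2\la)})$. By Proposition
\ref{fn}(i), the real-linear map $\mathcal L_N$ has norm $\gg N^{1-C/(2\la)}$ on
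$\mathcal R$. Thus the norms of the maps $N^{C/\la-1}\mathcal L_N$ tend to infinity. By the
uniform boundedness principle, $N^{C/\la-1}\mathcal L_N(f)$ is unbounded for a dense set of
$f\in\mathcal R$.

The open set $\{f\in\mathcal R:a_f(1)\neq0\}$ contains $P_1$, by Theorem \ref{ram} and
(\ref{p11}). So it meets this dense set, and after scaling we may assume that $a_f(1)=1$.
Lemma \ref{mu} with $\Delta=C/\la$ gives the lower bound for $\mu_f$. The upper bound is
the convexity bound.
\end{proof}

\begin{thmthree}
For every real $q>4$, every even $k\ge2$ and either sign $\ee$, there exists
$f\in\cS_k(\sqrt q,\ee)$ with $\sum_{n\le X}|a_f(n)|^2\ll X$ and $\mu_f(\sigma)=1-\sigma$
for all $0\le\sigma\le1$.
\end{thmthree}
\begin{proof}
Let $\mathcal B$ be the space of $f\in\cS$ for which $\|f\|:=\sup_\HH y^{k/2}|f(z)|$ is
finite. Parseval's identity on the line $y=1/X$ gives
$\sum_{n\le X}|a_f(n)|^2n^{k-1}\ll\|f\|^2X^k$. Summing over dyadic ranges, we get
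$\sum_{n\le X}|a_f(n)|^2\ll\|f\|^2X$. It follows that $\mathcal B$ is a Banach space, that
each $\mathcal L_N$ is continuous on it, and that $L_f(s)$ converges absolutely for
$\Re s>1$.

By parts (i) and (ii) of Proposition \ref{fn}, $\mathcal L_N$ has norm $\gg N$ on
$\mathcal B$. Hence there is an $f\in\mathcal B$ for which
$N^{-1}(\log N)\mathcal L_N(f)$ is unbounded. Lemma \ref{mu} applies to this $f$ with every
small $\Delta>0$, so $\mu_f(\sigma)\ge1-\sigma$. The convexity bound gives equality.
\end{proof}

\section{Smaller conductors}

We have not computed $q_0$, which depends on the inexplicit constant $\rho$ of Theorem
\ref{sp}. Our proof needs the saving in Proposition \ref{box} to exceed the loss
$\delta-1/2$, so it cannot reach $q$ close to $4$, where $\delta$ is close to $1$.
Square-root cancellation in (\ref{pmn}) would give $p(m,n)\ll_mn^{(\delta-1)/2+o(1)}$ for
every $\la>2$. It is therefore natural to ask whether Theorem \ref{mean} holds for all
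$q>4$ with the pointwise Ramanujan bound. We have not proved this, even for large $q$,
where the gap $C/\sqrt q$ remains. The range could not be extended to $q=4$. There the
solutions with coefficients bounded in mean square come from cusp forms on $\Gamma_0(4)$,
and $\mu_f(1/2)\le1/3$ by \cite{BMN}.

{\small
\begin{thebibliography}{99}

\bibitem{Be} A.~F. Beardon, The exponent of convergence of Poincar\'e series,
{\it Proc. London Math. Soc.} (3) 18 (1968), 461--483.

\bibitem{BK} B.~C. Berndt and M.~I. Knopp, {\it Hecke's Theory of Modular Forms and
Dirichlet Series}, World Scientific, 2008.

\bibitem{Bo} H. Bohr, On the summability function and the order function of Dirichlet
series, {\it Danske Vid. Selsk. Mat.-Fys. Medd.} 27 (1952), no.~4.

\bibitem{BMN} A.~R. Booker, M.~B. Milinovich and N. Ng, Subconvexity for modular form
$L$-functions in the $t$ aspect, {\it Adv. Math.} 341 (2019), 299--335.

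\bibitem{Bou} J. Bourgain, The discretized sum-product and projection theorems,
{\it J. Anal. Math.} 112 (2010), 193--236.

\bibitem{BD} J. Bourgain and S. Dyatlov, Fourier dimension and spectral gaps for hyperbolic
surfaces, {\it Geom. Funct. Anal.} 27 (2017), 744--771.

\bibitem{CG} J.~B. Conrey and A. Ghosh, Remarks on the generalized Lindel\"of hypothesis,
{\it Funct. Approx. Comment. Math.} 36 (2006), 71--78.

\bibitem{Go} A. Good, The square mean of Dirichlet series associated with cusp forms,
{\it Mathematika} 29 (1982), 278--295.

\bibitem{He} E. Hecke, \"Uber die Bestimmung Dirichletscher Reihen durch ihre
Funktionalgleichung, {\it Math. Ann.} 112 (1936), 664--699.

\bibitem{Iw} H. Iwaniec, {\it Topics in Classical Automorphic Forms}, Amer. Math. Soc.,
1997.

\bibitem{KMPSW} J. Kaczorowski, G. Molteni, A. Perelli, J. Steuding and J. Wolfart, Hecke's
theory and the Selberg class, {\it Funct. Approx. Comment. Math.} 35 (2006), 183--193.

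\bibitem{KP1} J. Kaczorowski and A. Perelli, On the structure of the Selberg class, I:
$0\le d\le1$, {\it Acta Math.} 182 (1999), 207--241.

\bibitem{KP7} J. Kaczorowski and A. Perelli, On the structure of the Selberg class, VII:
$1<d<2$, {\it Ann. of Math.} 173 (2011), 1397--1441.

\bibitem{KQ} J.-P. Kahane and H. Queff\'elec, Ordre, convergence et sommabilit\'e de
produits de s\'eries de Dirichlet, {\it Ann. Inst. Fourier} 47 (1997), 485--529.

\bibitem{Ko} W. Kohnen, Nonvanishing of Hecke $L$-functions associated to cusp forms inside
the critical strip, {\it J. Number Theory} 67 (1997), 182--189.

\bibitem{LPS} G. Leclerc, S. Paukkonen and T. Sahlsten, Fourier decay in parabolic
$C^{1+\alpha}$ systems with overlaps, arXiv:2505.15468.

\bibitem{LS} F. Lequen and T. Sahlsten, Quantitative Fourier decay for Patterson--Sullivan
measures of dimension larger than $1/2$, arXiv:2607.18010.

\bibitem{OSS} T. Orponen, N. de Saxc\'e and P. Shmerkin, On the Fourier decay of
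multiplicative convolutions, arXiv:2309.03068.

\bibitem{RS} D. Radchenko and M. Stoller, Fourier non-uniqueness sets from totally real
number fields, arXiv:2108.11828.

\bibitem{Sm} K. Smith, On Gabriel's convexity theorem and zeros in the extended Selberg
class, arXiv:2612.06113.

\bibitem{Ti} E.~C. Titchmarsh, {\it The Theory of the Riemann Zeta-Function}, 2nd ed.,
Oxford Univ. Press, 1986.

\bibitem{Wa} G.~N. Watson, {\it A Treatise on the Theory of Bessel Functions}, 2nd ed.,
Cambridge Univ. Press, 1944.

\end{thebibliography}
}

\end{document}
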